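\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Saint-Venant's principle and decay rates]{Saint-Venant's Principle and Optimal Decay Rates of Energy Minimizers in Three-Dimensional Nonlinearly Elastic Bars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves Saint-Venant's principle, in the energy form of Toupin, for minimizers in three-dimensional finite elasticity. The bar has a traction-free lateral surface and carries a self-equilibrated load of arbitrary size near one end. The stored energy function is coercive of order $p>3$ and may blow up as the Jacobian tends to zero. No convexity and no bound on the strain are assumed. The energy stored beyond distance $t$ from the end decays exponentially in $t$, uniformly in the length of the bar, at every rate below that of the linearized theory. For polyconvex materials no rate above the linear one is possible. The main step is a cut-off which joins a nearly rigid deformation to a rigid motion, keeps the Jacobian positive, and has a cost linear in the energy.
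\\[3mm]{\bf Keywords:} Saint-Venant's principle, Nonlinear elasticity, Energy minimizers, Determinant constraint, Schoenflies theorem, Decay rates
\end{abstract}
\maketitle

\section{Introduction and main results}

Saint-Venant's principle asserts that a long elastic bar, loaded near one end by forces in equilibrium, is almost undeformed away from that end. It is the usual justification for neglecting end effects in theories of beams. In finite elasticity, a deformation $y:\Omega\to\R^3$ has the energy
\[
\int_\Omega W(\nabla y)\,dx,
\]
where the stored energy function $W\ge0$ is finite and continuous on $\{\det F>0\}$ and equals $+\infty$ elsewhere. Throughout the paper we assume that
\begin{gather}
W(RF)=W(F)\ \text{ for }R\in SO(3),\qquad W(I)=0,\qquad W\text{ is }C^2\text{ near }I,\label{H1}\\
W(F)\ge c\big(\dist^2(F,SO(3))+\dist^p(F,SO(3))\big)\quad\text{for some }p>3,\ c>0,\label{H2}\\
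1+W(AFB)\le C(1+W(F))\quad\text{for all $F$ and all $A,B$ in a neighborhood of }I.\label{H3}
\end{gather}
Condition \eqref{H3} is the integrated form of Ball's multiplicative growth conditions \cite{Ball02}. It allows $W(F)\to\infty$ as $\det F\to0$. A model satisfying \eqref{H1}--\eqref{H3} is
\begin{equation}\label{model}
W(F)=\frac3p\bigg(\Big(\frac{|F|^2}{3}\Big)^{p/2}-1\bigg)+\frac1\gamma\big((\det F)^{-\gamma}-1\big),\qquad p>3,\quad\gamma>0.
\end{equation}

Let $\omega\subset\R^2$ be a bounded connected Lipschitz domain and $3\le L\le\infty$. Write $x=(x',x_3)$ and
\[
\Omega(a,b)=\omega\times(a,b),\qquad\Omega=\Omega(0,L),\qquad E_y(t)=\int_{\Omega(t,L)}W(\nabla y)\,dx .
\]
Two classes of deformations are considered. Ball's class $\A_0$ consists of the maps $y$ which are $W^{1,p}$ on bounded slabs of $\Omega$ and have $E_y(0)<\infty$. The class $\A_1$ also excludes local interpenetration. It consists of those $y\in\A_0$ which are limits, uniformly on bounded sets, of continuous maps $y_j:\Omega\to\R^3$ such that
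\begin{equation}\label{inj}
y_j(x)\ne y_j(\bar x)\quad\text{whenever }x\ne\bar x\text{ and }|x_3-\bar x_3|<1 .
\end{equation}
We write $\A$ for either class. When $\A=\A_0$, and only then, we assume in addition that
\begin{equation}\label{H4}
\big(|F|^3/\det F\big)^q\le C(1+W(F))\quad\text{for some }q>2\text{ and all $F$ with }\det F>0 .
\end{equation}
For \eqref{model} this holds if $3/p+1/\gamma<1/2$.

A map $y\in\A$ is called a \emph{minimizer} if
\begin{equation}\label{min}
E_y(0)\le E_z(0)\quad\text{for all }z\in\A\text{ with }z=y\text{ on }\Omega(0,1).
\end{equation}
Thus the boundary is traction-free for $x_3>1$, while the loads or displacements imposed on $\overline{\Omega(0,1)}$ are arbitrary.

In linear elasticity, exponential decay of the energy was proved by Toupin \cite{Toupin} for three-dimensional cylinders and by Knowles \cite{Knowles} in the plane. The later developments are surveyed in \cite{HK83,Horgan}. In the nonlinear theory, Roseman \cite{Roseman} and Breuer and Roseman \cite{BR} obtained exponential decay for solutions whose strains are assumed to be small. Mielke \cite{Mielke} described the solutions with uniformly small strain by a center manifold. Finite anti-plane shear was treated in \cite{HK81}, and a plane theory with small displacement gradients in \cite{HP}. Knops and Payne \cite{KP} and Galdi, Knops and Rionero \cite{GKR} derived growth and decay estimates for regular solutions under additional constitutive inequalities.

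For large loads, the solutions known to exist are the minimizers constructed by Ball \cite{Ball77}. His theory provides neither pointwise bounds on the strain nor the weak Euler--Lagrange equation, see \cite{Ball02}, so the results above do not apply to them. A direct comparison argument is obstructed by the determinant constraint, because a convex combination of two deformations can have infinite energy. A cut-off respecting this constraint was found for planar bi-Lipschitz maps in \cite{BK}. In three dimensions, the extension theorems of \cite{HKO} and the approximation theorem of the recent preprint \cite{OAI} concern Sobolev norms, which do not control a singular energy. To our knowledge, Saint-Venant's principle has remained open for such energies and large loads.

Our purpose is to prove it for minimizers and to identify the rate. We begin with the linearized problem. Let $W_0(G)=\frac12D^2W(I)[G,G]$. By \eqref{H1} and \eqref{H2}, $W_0(G)$ is comparable to $|G+G^T|^2$. Set
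\[
\E_v(t)=\int_{\Omega(t,\infty)}W_0(\nabla v)\,dx,
\]
and let $\mathcal H$ be the space of $v:\Omega(0,\infty)\to\R^3$ which are $H^1$ on bounded slabs and have $\E_v(0)<\infty$. Call $v\in\mathcal H$ a \emph{linear solution} if $\E_v(0)\le\E_w(0)$ for all $w\in\mathcal H$ equal to $v$ near $\{x_3=0\}$. The linear decay rate is
\begin{equation}\label{lambda}
\lambda=\sup\Big\{\kappa:\ \exists\,C\ \text{ with }\ \E_v(t)\le Ce^{-2\kappa t}\E_v(0)\ \text{ for all linear solutions $v$, }t\ge0\Big\}.
\end{equation}
It is positive by Toupin's argument.

\begin{theorem}\label{main}
For every $\kappa\in(0,\lambda)$ there is a constant $C$, depending only on $\omega$, $W$ and $\kappa$, such that for every $L\in[3,\infty]$ and every minimizer $y$,
\begin{equation}\label{decay}
E_y(t)\le Ce^{CE_y(0)}E_y(0)\,e^{-2\kappa t}\quad\text{for }0\le t<L .
\end{equation}
Moreover, there is a rigid motion $r(x)=Rx+b$ such that, for all these $t$,
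\begin{equation}\label{rigid}
\int_{\Omega(t,L)}\big(|y-r|^2+|\nabla y-R|^2+|\nabla y-R|^p\big)dx\le Ce^{CE_y(0)}E_y(0)\,e^{-2\kappa t}.
\end{equation}
\end{theorem}

Recall that $W$ is polyconvex if it is a convex lower semicontinuous function of $(F,\operatorname{cof}F,\det F)$. This is the case for \eqref{model}.

\begin{theorem}\label{loads}
Suppose in addition that $W$ is polyconvex.\\
(i) Let $\nu$ be an $\R^3$-valued measure on $\overline{\Omega(0,1)}$ with zero resultant and total variation $\|\nu\|$. Then $E_y(0)-\int y\cdot d\nu$ attains its minimum on $\A$. Every $y$ attaining it satisfies \eqref{decay}, \eqref{rigid} and
\[
E_y(0)\le C\|\nu\|^{p/(p-1)},
\]
where $C$ is independent of $L$ and $\nu$.\\
(ii) If $\kappa>\lambda$, then \eqref{decay} fails for every $C$, even among minimizers with $L=\infty$ and arbitrarily small energy.
\end{theorem}

\begin{remark}
The size of the load has no influence on the rate. The factor $e^{CE_y(0)}$ only delays the decay by a distance proportional to the stored energy. No moment condition is needed in Theorem \ref{loads}, since the bar is free to rotate.
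\end{remark}

\begin{remark}
The theorems do not cover equilibria which are not minimizers, energies with $p\le3$, incompressible materials, or contact between distant parts of the bar. Nothing is claimed for $\kappa=\lambda$.
\end{remark}

Let us describe the proof. Exponential decay follows once the energy beyond a slab is bounded by a multiple of the energy in the slab. This requires an admissible competitor which passes from $y$ to a rigid motion within the slab. We build it by composing $y$ with locally bi-Lipschitz maps, whose effect is controlled by \eqref{H3}. As in the torus trick of Kirby \cite{Kirby,EK} and its Lipschitz version by Sullivan \cite{Sullivan}, we pull $y$ back by an immersion of a punctured manifold and then fill the punctures. The classical Schoenflies constructions \cite{Brown,Gehring} use $y^{-1}$, which here may have infinite energy or fail to exist. We instead collapse the interior of each puncture to a point, in both the domain and the target. Normal surface theory bounds the distortion of the collapse, and the volume can be made to shrink much faster than the distortion grows. The sharp rate then comes from linearization.

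Section \ref{sec2} contains the estimates for $W$ and the topological lemmas. The punctures are filled in Section \ref{sec3}, and the cut-off is constructed in Section \ref{sec4}. Both theorems are proved in Section \ref{sec5}.

\section{Basic Estimates And Quantitative Engulfing}\label{sec2}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\omega$ and $W$. We write $B_r$ for the open ball of radius $r$ about the origin, and $aO$ for the concentric dilate of a ball $O$. An embedding is a continuous injective map. It is called $\Lambda$-bi-Lipschitz if it and its inverse are locally $\Lambda$-Lipschitz. A matrix $A$ is called $\Lambda$-bounded if $\det A>0$ and $|A|,|A^{-1}|\le\Lambda$. Put
\[
V(F)=W(F)+|F-I|^2,\qquad J(y,U)=\int_U\big(V(\nabla y)+|y-x|^2\big)dx .
\]

\begin{lemma}\label{algebra}
There are $C$ and $m$ such that
\begin{align}
|F-I|^p&\le CV(F),\label{coercive}\\
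1+V(AFB)&\le C\Lambda^m(1+V(F))\quad\text{if $A,B$ are $\Lambda$-bounded}.\label{crude}
\end{align}
If $|A-I|\le\frac12$ and a positive multiple of $P$ is $\Lambda$-bounded, then
\begin{equation}\label{conj}
V(AP^{-1}FP)\le C\Lambda^m\big(V(F)+|A-I|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{coercive} follows from \eqref{H2}. By polar decomposition, a $\Lambda$-bounded matrix is a product of at most $C\log(2\Lambda)$ matrices from the neighborhood in \eqref{H3}. This gives \eqref{crude}.

For $G=AP^{-1}FP$ one has $|G-I|\le C\Lambda^2(|F-I|+|A-I|)$. If $G$ is in a small fixed neighborhood of $I$, then $V(G)\le C|G-I|^2$ by \eqref{H1}. Otherwise $1\le C\Lambda^4(V(F)+|A-I|^2)$, and \eqref{conj} follows from \eqref{crude} after increasing $m$.
\end{proof}

If $U$ is a fixed bounded Lipschitz domain and $J(y,U)\le1$, then \eqref{coercive} and Morrey's inequality give
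\begin{equation}\label{morrey}
\|y-\id\|_{C^{0,\alpha}(\overline U)}\le C_UJ(y,U)^{1/p},\qquad\alpha=1-3/p .
\end{equation}
By \eqref{H2}, the rigidity theorem \cite[Theorem 3.1]{FJM} and the Poincar\'e inequality, for every $y$ there is a rigid motion $r$ with
\begin{equation}\label{fjm}
J(r^{-1}\circ y,U)\le C_U\int_UW(\nabla y)\,dx .
\end{equation}

The next two lemmas concern the following situation. Let $0<h<1$, and let $X,Y$ be compact connected subsets of $\Sp^3=\R^3\cup\{\infty\}$ with $\overline B_2\subset X$ and $\Sp^3\setminus B_5\subset Y$. Assume that there is a continuous map $f:\Sp^2\to\R^3$ such that
\begin{equation}\label{sep}
\dist(f(\Sp^2),X\cup Y)\ge h\quad\text{and $f$ has nonzero winding number about }0 .
\end{equation}
The winding number is nonzero on $X$ and zero on $Y$, so $\dist(X,Y)\ge2h$. Normal surfaces were used for a related quantitative purpose by Hass and Lagarias \cite{HL}.

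\begin{lemma}\label{collar}
There is an $\exp(Ch^{-3})$-bi-Lipschitz embedding $\mathfrak c:\Sp^2\times[0,1]\to B_5\setminus(X\cup Y)$ such that each sphere $\mathfrak c(\Sp^2\times\{s\})$ separates $X$ from $Y$.
\end{lemma}

\begin{proof}
\emph{Step 1. A separating normal sphere.} Scale a fixed periodic triangulation of $\R^3$ to mesh $h/8$. Let $X'$ and $Y'$ be the unions of the closed simplices meeting $X$ and $Y$, with $\infty$ added to $Y'$. Remove the interiors of their regular neighborhoods in the second barycentric subdivision, and let $M$ be the component of the remainder which contains $f(\Sp^2)$. It is a compact orientable $3$-manifold made of $n_0\le Ch^{-3}$ tetrahedra, whose shapes belong to a fixed finite list.

Since $0\notin M$, the map $f$ is not null-homotopic in $M$. By the sphere theorem \cite[Chapter 4]{Hempel}, $M$ is reducible. A reducible compact orientable triangulated $3$-manifold contains a vertex normal sphere which bounds no ball (\cite[Lemma 5.1]{JT}, see also \cite[Theorem 5.4]{Lackenby}). The normal coordinates of a vertex surface are at most $2^{7n_0}$ by \cite[Lemma 6.1]{HLP}. Hence $M$ contains a normal sphere $\Sigma$ which bounds no ball in $M$ and meets the edges in $n\le\exp(Ch^{-3})$ points.

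By Alexander's theorem, both sides of $\Sigma$ in $\Sp^3$ are balls. If the connected sets $X'$ and $Y'$ were on the same side, the other side would lie in $M$. So $\Sigma$ separates $X$ from $Y$.

\emph{Step 2. The collar.} Space the vertices of $\Sigma$ evenly in the middle third of each edge. Make each normal triangle flat. Make each normal quadrilateral a union of two flat triangles, with the diagonals in one tetrahedron all joining the same pair of edges.

We check that these discs are disjoint for any placement of the vertices in the correct order. If one disc is a triangle, the vertices of the other lie strictly on one side of its plane. For quadrilaterals, use barycentric coordinates $\mu_0,\dots,\mu_3$. Let the vertex on the edge $ij$, where $i\in\{0,1\}$ and $j\in\{2,3\}$, be given by $\mu_j=b_{ij}\mu_i$, and let the diagonal join the edges $02$ and $13$. The half $T_1$ with a vertex on the edge $03$ satisfies
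\[
\mu_2\le b_{02}\mu_0,\qquad\mu_3\ge b_{13}\mu_1,
\]
and the other half $T_2$ satisfies the opposite inequalities. Let a second quadrilateral $T_1'\cup T_2'$ have $b'_{ij}>b_{ij}$. Then $T_1\cap T_2'$ lies in the edge $13$ and $T_2\cap T_1'$ lies in the edge $02$, so both are empty. Also $T_i'$ lies strictly on one side of the plane of $T_i$. This proves disjointness.

At each vertex of $\Sigma$, let $\xi$ be the vector of the edge through it, directed to the outside of $\Sigma$. Extend $\xi$ affinely over the flat triangles. For $0\le s\le1/(12n)$ the moved vertices keep their order and stay in the middle thirds. By the preceding paragraph, $(x,s)\mapsto x+s\xi(x)$ embeds $\Sigma\times[0,1/(12n)]$ in $M$.

The plane of each moved flat triangle is crossed transversally, and in the same direction, by the three edge vectors at its vertices. Up to scaling, these configurations range over a compact set. Hence on each prism the singular values of the differential lie in $[ch,C]$.

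\emph{Step 3. The parametrization.} A plane triangulation with $n$ vertices has a straight line drawing with integer vertices in $[0,2n]^2$ \cite{FPP}. Thus $\Sigma$ minus one open triangle is simplicially isomorphic to a triangulated plane triangle, all of whose faces have area at least $\frac12$ and diameter at most $3n$. Send the omitted triangle to a second copy of the large triangle. This gives a $(Cn/h)^C$-bi-Lipschitz map, in the intrinsic metrics, from $\Sigma$ onto the double of an equilateral triangle, and hence onto $\Sp^2$. Combining it with Step 2 and rescaling $s$ proves the lemma.
\end{proof}

\begin{lemma}\label{engulf}
There is an $\exp(Ch^{-3})$-bi-Lipschitz homeomorphism $g$ of $\R^3$ such that $g=\id$ on $Y\cap\R^3$ and $g(X)\subset B_1$.
\end{lemma}

\begin{proof}
We follow Brown's argument \cite{Brown} and keep track of the constants. Let $\Lambda=\exp(Ch^{-3})$ be the constant of Lemma \ref{collar}, and use the spherical metric on $\Sp^3$. The maps $H_1,H_2,H_3$ below only move and dilate round balls of radius at least $\Lambda^{-C}$. They can be composed from uniformly smooth diffeomorphisms, M\"obius maps and radial maps, and are $\Lambda^C$-bi-Lipschitz.

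Let $D_s$ be the compact region enclosed by $\mathfrak c(\Sp^2\times\{s\})$. These regions increase with $s$, and $X\subset D_0$, $D_1\cap Y=\emptyset$. Define $\psi:D_1\to\overline B_1$ by $\psi=0$ on $D_0$ and $\psi(\mathfrak c(\vartheta,s))=s\vartheta$. It is $C\Lambda/s$-bi-Lipschitz outside $D_s$.

Choose a round open ball $O$ of radius $\Lambda^{-C}$ with $3O\subset D_{2/3}\setminus D_{1/3}$. Let $H_1$ be a homeomorphism of $\overline B_1$, equal to the identity near $\partial B_1$, such that $H_1(\psi(O))\supset\overline B_{1/4}$. On $\Sp^3\setminus O$ put
\[
\Gamma=\psi^{-1}\circ H_1\circ\psi\ \text{ in }D_1\setminus O,\qquad\Gamma=\id\ \text{ outside }D_1 .
\]
The map $\Gamma$ is continuous and its image misses $B_2$. Its only nontrivial fiber is $D_0$, which is sent to a point $a$. There are small $\varrho,s_0\ge\Lambda^{-C}$ with
\[
\Gamma(D_{s_0})\subset B(a,\varrho/2),\qquad B(a,2\varrho)\subset\Gamma(D_{1/4}).
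\]

Let $H_2$ be a homeomorphism of $\Sp^3$ which is the identity on $B(a,\varrho)$ and maps $\Sp^3\setminus B_2$ into $B(a,2\varrho)$. Set $\iota=\id$ on $D_0$ and $\iota=\Gamma^{-1}\circ H_2\circ\Gamma$ elsewhere. Then $\iota$ embeds $\Sp^3\setminus O$ in $D_{1/4}$. It is the identity on $\Gamma^{-1}(B(a,\varrho))$. At all other points, both $x$ and $\iota(x)$ lie outside $D_{s_0}$. Hence $\iota$ is $\Lambda^C$-bi-Lipschitz.

Finally, let $H_3$ be a homeomorphism of $\Sp^3$ which is the identity on $2O$ and maps $\Sp^3\setminus3O$ into $B_1$. Define $g=\iota\circ H_3\circ\iota^{-1}$ on the open set $\iota(\Sp^3\setminus\overline O)$, and $g=\id$ elsewhere. This is a $\Lambda^C$-bi-Lipschitz homeomorphism supported in $D_{1/4}$. Since $\iota=\id$ on $D_0\supset X\cup B_1$, one has $g(X)=H_3(X)\subset B_1$.
\end{proof}

\section{The Extension From A Spherical Shell}\label{sec3}

In this section $\mathcal S=\overline B_9\setminus B_1$, and $y\in W^{1,p}(\mathcal S)$ is the uniform limit of embeddings $y_j:\mathcal S\to\R^3$ with $|y_j-x|\le\frac1{10}$. We first fill the shell with bounded energy, and then make the bound linear.

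\begin{lemma}\label{rough}
If $J(y,\mathcal S)\le1$, then there are embeddings $\hat y_j$ of $\overline B_9$, equal to $y_j$ outside $B_5$, which converge uniformly to a map $\hat y\in W^{1,p}(B_9)$ with $\int_{B_9}V(\nabla\hat y)\,dx\le C$.
\end{lemma}

\begin{proof}
\emph{Step 1. Engulfing the sublevel sets.} For $k\ge1$ put
\[
a_k=3+\frac1k,\qquad\eta_k=a_k-a_{k+1},\qquad K_k=\overline B_2\cup\{x\in\mathcal S:|y(x)|\le a_k\}.
\]
Given $k$, choose $j$ with $|y_j-y|\le\eta_k/16$ and set
\[
X=\overline B_2\cup\{|y_j|\le a_{k+1}+\eta_k/4\},\qquad Y=(\Sp^3\setminus B_5)\cup\{|y_j|\ge a_k-\eta_k/4\}.
\]
Then $K_{k+1}\subset X$ and $\Sp^3\setminus K_k\subset Y$. By degree theory, $y_j(\mathcal S)$ contains $\{\frac32\le|z|\le8\}$. As $y_j^{-1}$ is continuous there and within $\frac1{10}$ of the identity, $X$ and $Y$ are connected.

Let $f$ be the restriction of $y_j^{-1}$ to the sphere of radius $a_{k+1}+\eta_k/2$. Its winding number about $0$ is one. The values of $y$ on the image of $f$ differ from those on $(X\cup Y)\cap\mathcal S$ by at least $\eta_k/8$. By \eqref{morrey}, condition \eqref{sep} holds with $h=ck^{-2/\alpha}$. Put $\beta=1+6/\alpha$. Lemma \ref{engulf} gives an $\exp(Ck^{\beta-1})$-bi-Lipschitz homeomorphism $g_k$ of $\R^3$ with
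\[
g_k=\id\ \text{ outside }K_k,\qquad g_k(K_{k+1})\subset B_1 .
\]

\emph{Step 2. The collapsing maps.} Let $\theta_k=\exp(-k^\beta)$. Let $\sigma_k$ be the radial homeomorphism which is $x\mapsto\theta_kx$ on $B_1$, is the identity outside $B_2$, and has an affine profile in between. Define
\[
G_k=\sigma_k\circ g_k,\qquad\Phi_k=G_1\circ\dots\circ G_k,\qquad\rho_k=\theta_1\cdots\theta_{k-1}.
\]
Each $G_k$ is the identity outside $K_k$, so it preserves $K_k$ and the orientation. On $K_{k+1}$ it equals $\theta_kg_k$ and takes values in $B_1\subset K_k$. By induction,
\[
\Phi_{k-1}=(\theta_1g_1)\circ\dots\circ(\theta_{k-1}g_{k-1})\quad\text{on }K_k .
\]
Consequently
\begin{equation}\label{DPhi}
\rho_k^{-1}\nabla\Phi_k\ \text{ is $e^{Ck^\beta}$-bounded a.e. on }K_k,\qquad\operatorname{diam}\Phi_k(K_k)\le\rho_ke^{Ck^\beta}.
\end{equation}
On the other hand,
\begin{equation}\label{rho}
\rho_k\le\exp\Big(-\frac{(k-1)^{\beta+1}}{\beta+1}\Big).
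\end{equation}
Hence the nested compact sets $\Phi_k(K_k)$ shrink to a point $o$, and $\Phi_k$ converges uniformly to a map $\Phi$. This map equals $\Phi_k$ outside $K_{k+1}$. It sends $\bigcap_kK_k$ to $o$ and is a locally bi-Lipschitz homeomorphism from the complement onto $\R^3\setminus\{o\}$.

Apply the same construction, with the same $\theta_k$, to the identity in place of $y$. This gives maps $\Psi_k$, $\Psi$ and a point $o'$ with the same properties, where $K_k$ is replaced by $\overline B_{a_k}$.

\emph{Step 3. The energy.} Define $\hat y=\Psi\circ y\circ\Phi^{-1}$ on $\overline B_9\setminus\{o\}$, and $\hat y(o)=o'$. This map is continuous and equals $y$ outside $B_5$. It is locally $W^{1,p}$ away from $o$. The chain rule applies, because $\det\nabla y>0$ a.e. and so preimages of null sets under $y$ are null.

The map $y$ sends $K_k\setminus K_{k+1}$ into $\overline B_{a_k}\setminus\overline B_{a_{k+1}}$. Therefore the two factors $\rho_k$ cancel in $\nabla\Psi(y)\nabla y(\nabla\Phi)^{-1}$. By \eqref{crude}, \eqref{DPhi} and a change of variables,
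\[
\int_{\Phi(K_k\setminus K_{k+1})}V(\nabla\hat y)\,dx\le C\rho_k^3e^{Ck^\beta}\int_{K_k\setminus K_{k+1}}(1+V(\nabla y))\,dx .
\]
The coefficient is bounded in $k$ by \eqref{rho}. Summation gives the energy bound. Since a point is removable, \eqref{coercive} shows that $\hat y\in W^{1,p}(B_9)$.

\emph{Step 4. The embeddings.} The sphere $y_j(\partial B_2)$ is bicollared, so it bounds a closed ball by the generalized Schoenflies theorem \cite{Brown}. Thus there is an embedding $\bar y_j$ of $\overline B_9$ equal to $y_j$ outside $B_2$. The embedding $\Psi_k\circ\bar y_j\circ\Phi_k^{-1}$ equals $y_j$ outside $B_5$.

For fixed $k$ and $j\to\infty$, it converges uniformly to $\hat y$ outside $\Phi_k(K_{k+1})$. On $\Phi_k(K_{k+1})$, for large $j$, both maps take values in $\Psi_k(\overline B_{a_k})$. The diameter of this set tends to zero as $k\to\infty$. Taking $k=k(j)\to\infty$ slowly enough gives $\hat y_j$.
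\end{proof}

\begin{lemma}\label{fill}
There is $\epsilon_0>0$ with the following property. If $J(y,\mathcal S)\le\epsilon_0$, then there are embeddings $y_j^*$ of $\overline B_9$, equal to $y_j$ outside $B_8$, which converge uniformly to a map $y^*\in W^{1,p}(B_9)$ with
\[
\int_{B_9}V(\nabla y^*)\,dx\le CJ(y,\mathcal S).
\]
\end{lemma}

\begin{proof}
Write $J=J(y,\mathcal S)$. If $J=0$, take $\Psi=\Phi$ in the preceding proof. Otherwise let $\delta=CJ^{1/p}\ge\sup|y-x|$ and $\eta=\delta^{1/3}$. Fix $N\ge\max\{p,m+5\}$ and a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,6]$ and $\chi=1$ on $[7,\infty)$. Put
\[
\zeta(x)=\eta+(1-\eta)\chi(|x|),\qquad\Theta(x)=\zeta(x)^Nx .
\]
The map $\Theta$ is a diffeomorphism of $\R^3$. The matrix $\zeta^{-N}\nabla\Theta$ is $C/\zeta$-bounded, and
\[
|(\nabla\Theta)^{-1}|\le C\zeta^{-N},\qquad|\nabla^2\Theta|\le C\zeta^{N-2},\qquad\det\nabla\Theta\le C\zeta^{3N-1}.
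\]
Define $y^*=\Theta\circ\hat y\circ\Theta^{-1}$ and $y_j^*=\Theta\circ\hat y_j\circ\Theta^{-1}$. Only the energy bound needs proof.

Let $5\le|x|\le9$, so that $\hat y(x)=y(x)$. Then $\nabla y^*(\Theta(x))=AP^{-1}\nabla y(x)P$, where $P=\nabla\Theta(x)^{-1}$ and $A=\nabla\Theta(y(x))P$. Since $\delta=\eta^3$ is small, $\zeta$ is comparable to $\zeta(x)$ on the segment from $x$ to $y(x)$. Hence $|A-I|\le C\zeta^{-2}|y-x|\le\frac12$. By \eqref{conj},
\[
\int_{\Theta(B_9\setminus B_5)}V(\nabla y^*)\,dx\le C\int_{\mathcal S}\zeta^{3N-1-m}\big(V(\nabla y)+\zeta^{-4}|y-x|^2\big)dx\le CJ .
\]
If $x\in B_5$, then $x$ and $\hat y(x)$ lie in $B_6$, where $\Theta$ is the dilation by $\eta^N$. Thus
\[
\int_{\Theta(B_5)}V(\nabla y^*)\,dx=\eta^{3N}\int_{B_5}V(\nabla\hat y)\,dx\le C\delta^N\le CJ .\qedhere
\]
\end{proof}

\section{The Cut-Off Of Deformations}\label{sec4}

We use the following relative form of Hirsch's immersion theorem, see \cite{Hirsch} and \cite[Section 7.2]{EM}. Let $U,U'$ be $3$-manifolds without boundary. Let $K\subset U$ be a closed codimension zero submanifold, possibly empty, such that no component of $U\setminus K$ has compact closure. Suppose that a smooth map $f:U\to U'$ is covered by a fiberwise isomorphism $TU\to TU'$ which equals $df$ near $K$. Then this pair is homotopic, relative to $K$, to an immersion and its differential.

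Let $\R^3_-=\{x_3<0\}$ and $d(x)=\min\{|x_3|,1\}$.

\begin{lemma}\label{immersion}
There are balls $O_i=B(x^i,r_i)$ with $r_i=d(x^i)/100$, such that the balls $20O_i$ are disjoint and lie in $\{-1<x_3<0\}$, and a smooth orientation preserving immersion $\pi:\R^3_-\setminus\bigcup_i\frac12\overline O_i\to\R^3$ with $\pi=\id$ for $x_3\le-1$ and
\begin{equation}\label{pi}
|\pi-\id|\le C,\qquad|\nabla\pi|\le Cd^{-1},\qquad|(\nabla\pi)^{-1}|\le Cd,\qquad|\nabla^2\pi|\le Cd^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb T^2=\R^2/\mathbb Z^2$ and $x^*=(0,0,-\frac34)$. By the immersion theorem, there is an immersion $g:\mathbb T^2\times\R\to\R^3$ whose gradient is homotopic to the constant $I$ as a map into $GL^+(3)$. The gradient of $x\mapsto g(2x)$ has the same property. By the relative theorem, there is an immersion $G$ of $(\mathbb T^2\times[-1,-\frac12])\setminus\{x^*\}$ which equals $g(x)$ near $x_3=-1$ and $g(2x)$ near $x_3=-\frac12$.

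Regard $G$ as a periodic map and extend it smoothly to $-\frac12<x_3<0$ by $G(x)=G(2x)$. Its punctures are the points $2^{-k}(x^*+\mathbb Z^2\times\{0\})$, $k\ge0$. Take the balls $O_i$ centered at these points. By compactness and scaling, $G$ is bounded and satisfies the three derivative estimates in \eqref{pi} outside the balls $\frac12O_i$.

If $k_0$ is large, the matrices $\nabla G+sI$, $0\le s\le1$, are therefore invertible there for $-2^{-k_0}\le x_3<0$, with inverses bounded by $Cd$. Put $\pi=\id+G$ in this region. It induces an immersion into $\mathbb T^2\times\R$ whose gradient on $\{x_3=-2^{-k_0}\}$ is homotopic to $I$.

Apply the relative theorem to $(\mathbb T^2\times[-1,-2^{-k_0}])\setminus\{x^*\}$, with target $\mathbb T^2\times\R$, to join this immersion to the identity near $x_3=-1$. Lift the result to $\R^3$, and discard the balls with $0<k<k_0$. In this last layer \eqref{pi} holds by periodicity.
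\end{proof}

\begin{lemma}\label{plane}
There are $R_0$, $\epsilon_1$ and $C$ with the following property. Let $U\subset\R^2$ be bounded and open, and
\[
Z=\{x:\dist(x',U)<R_0,\ |x_3|<R_0\}.
\]
Let $y\in W^{1,p}(Z)$ be the uniform limit of embeddings $y_j$ of $Z$, with $J(y,Z)\le\epsilon_1$. Then for large $j$ there are embeddings $\tilde y_j$ of $U\times(-3,\infty)$ with
\[
\tilde y_j=y_j\ \text{ for }x_3\le-2,\qquad\tilde y_j=\id\ \text{ for }x_3\ge0,\qquad|\tilde y_j-x|<\tfrac12 .
\]
They converge uniformly to a map $\tilde y$ which is $W^{1,p}$ on bounded sets and satisfies
\[
\int_{U\times(-3,\infty)}V(\nabla\tilde y)\,dx\le CJ(y,Z).
\]
\end{lemma}

\begin{proof}
We work in $Z'=\{\dist(x',U)<1,\ -3<x_3<0\}$. Take $R_0$ so large that $\pi$ sends the part of $Z'$ where it is defined into $Z$, at distance at least $2$ from $\partial Z$. By \eqref{morrey}, $|y-\id|$ and, for large $j$, $|y_j-\id|$ are at most $\delta=C\epsilon_1^{1/p}$ on this image.

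\emph{Step 1. The pull-back.} Let $x\in Z'\setminus\bigcup O_i$. By \eqref{pi}, $\pi$ is injective on $B(x,c\,d(x))$, and the image of this ball contains a ball of fixed radius about $\pi(x)$. If $\epsilon_1$ is small, there is a unique $\tilde y(x)\in B(x,c\,d(x))$ with
\[
\pi(\tilde y(x))=y(\pi(x)),\quad\text{and}\quad|\tilde y(x)-x|\le Cd(x)\,|y(\pi(x))-\pi(x)| .
\]
Define $\tilde y_j$ in the same way. If $\tilde y_j(x)=\tilde y_j(\bar x)$, then $\pi(x)=\pi(\bar x)$ and $|x-\bar x|\le C\delta d(x)$, so $x=\bar x$. Thus $\tilde y_j$ is an embedding.

One has $\nabla\tilde y=AP^{-1}\nabla y(\pi)P$ with $P=\nabla\pi(x)$ and $A=\nabla\pi(\tilde y(x))^{-1}P$. By \eqref{pi}, $|A-I|\le C|y(\pi)-\pi|$. Hence \eqref{conj} gives
\begin{equation}\label{pull}
V(\nabla\tilde y)+d^{-2}|\tilde y-x|^2\le C\,\mathfrak f\circ\pi,\qquad\text{where }\ \mathfrak f=V(\nabla y)+|y-\id|^2 .
\end{equation}
Over a unit square in the $x'$-plane, the set where $2^{-k-1}\le d\le2^{-k}$ is covered by $C4^k$ of the balls above. On each of them $\pi$ is injective and $\det\nabla\pi\ge c8^k$. Their images lie within a bounded distance of the square. Summing over the squares and over $k$,
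\begin{equation}\label{sum}
\int_{Z'\setminus\bigcup O_i}\mathfrak f\circ\pi\,dx\le C\sum_{k\ge0}4^k8^{-k}\int_Z\mathfrak f\,dx\le CJ(y,Z).
\end{equation}

\emph{Step 2. Filling the holes.} Consider the balls for which $9O_i$ meets $U\times\R$. Rescale $9\overline O_i\setminus O_i$ to $\mathcal S$, in both the domain and the target. This shell is covered by a bounded number of the balls above. By \eqref{pull}, the rescaled map $\tilde y$ has
\[
J_i\le Cr_i^{-3}\int_{9O_i\setminus O_i}\mathfrak f\circ\pi\,dx\le C\epsilon_1,
\]
where $J_i$ is its value of $J(\cdot,\mathcal S)$. For small $\epsilon_1$, Lemma \ref{fill} applies to all these shells and all large $j$ at once. Redefine $\tilde y$ and $\tilde y_j$ in $8O_i$ accordingly. The new energy in $9O_i$ is at most $Cr_i^3J_i$, so the total is at most $CJ(y,Z)$ by \eqref{sum}.

The new $\tilde y_j$ is injective on $9O_i$ and maps $8O_i$ into $8.1\overline O_i$. No point outside $9O_i$ is sent there. Hence $\tilde y_j$ is injective. Moreover $|\tilde y_j-x|\le d/4$, and the same holds for $\tilde y$. So these maps preserve $\R^3_-$ and extend continuously by the identity to $x_3\ge0$.

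Only finitely many holes meet $\{d\ge\epsilon\}$ for any $\epsilon>0$, so $\tilde y_j\to\tilde y$ uniformly. Finally, $\tilde y$ is continuous and has an $L^p$ gradient on both sides of $\{x_3=0\}$. It is therefore $W^{1,p}$ across this plane.
\end{proof}

We now carry the cut-off up to the lateral surface. It is important for the sharp rate that the constant below does not depend on the thickness $\tau$.

\begin{lemma}\label{cutoff}
There is $C$, and for each $\tau\in(0,\frac12]$ there is $\epsilon(\tau)>0$, with the following property. Let $s\ge2$, and let $y$ belong to the class $\A$ of the bar $\Omega(0,s+1)$, with $J(y,\Omega(s-2,s+1))\le\epsilon(\tau)$. Then there is $\tilde y$ in the class $\A$ of $\Omega(0,\infty)$ such that $\tilde y=y$ for $x_3\le s-\tau$, $\tilde y=\id$ for $x_3\ge s$, and
\begin{equation}\label{cost}
\int_{\Omega(s-\tau,s)}V(\nabla\tilde y)\,dx\le C\int_{\Omega(s-\tau,s+\tau)}\big(V(\nabla y)+\tau^{-2}|y-x|^2\big)dx .
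\end{equation}
\end{lemma}

\begin{proof}
Since $\omega$ is Lipschitz, there is a smooth compactly supported vector field on $\R^2$ whose flow $\varphi_a$ satisfies $\dist(\varphi_a(\omega),\R^2\setminus\omega)\ge ca$ and $\varphi_a(\omega)\subset\omega$ for $0\le a\le1$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,-\frac34]$ and $\chi=1$ on $[-\frac12,\infty)$. The diffeomorphism
\[
\Pi(x)=\big(\varphi_{\tau\chi((x_3-s)/\tau)}(x'),x_3\big)
\]
maps the bar into itself. Its gradient is $C$-bounded, and $|\nabla^2\Pi|\le C/\tau$. If $\sigma=c_1\tau$ with $c_1$ small, then $\Pi$ maps
\[
Z=\{\dist(x',\omega)<R_0\sigma,\ |x_3-s|<R_0\sigma\}
\]
into $\Omega(s-\frac\tau2,s+\frac\tau2)$, at distance at least $c\tau$ from the lateral surface. By \eqref{morrey}, we may choose $\epsilon(\tau)$ so that $|y-x|/\sigma$ is as small as we wish on $\Omega(s-2,s+1)$.

Put $y'=y$ on $\Omega(0,s-\tau)$ and $y'=\Pi^{-1}\circ y\circ\Pi$ on $\Omega(s-2,s+\tau)\cup Z$. The two definitions agree on the overlap. By \eqref{conj}, the integral of $V(\nabla y')+\sigma^{-2}|y'-x|^2$ over $\Omega(s-\tau,s+\tau)\cup Z$ is bounded by the right side of \eqref{cost}.

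Suppose first that $\A=\A_1$, and define $y_j'$ from the maps in \eqref{inj} in the same way. They are embeddings on $Z$. After a translation and a dilation by $1/\sigma$, Lemma \ref{plane} applies if $\epsilon(\tau)$ is small. Let $\tilde y,\tilde y_j$ be the resulting maps for $x_3>s-3\sigma$, and let them equal $y',y'_j$ for $x_3<s-2\sigma$. Then \eqref{cost} holds and $\tilde y_j\to\tilde y$ uniformly.

To check \eqref{inj}, suppose that $\tilde y_j(x)=\tilde y_j(\bar x)$ and $|x_3-\bar x_3|<1$. If both points lie in $\{x_3<s-\tau\}$, they coincide by \eqref{inj} for $y_j$. Otherwise both lie in $\{x_3>s-2\}$, where $|\tilde y_j-\id|<\sigma/2$, and so $|x-\bar x|<\sigma$. Then either both lie in $\{x_3<s-2\sigma\}$, where $\tilde y_j=\Pi^{-1}\circ y_j\circ\Pi$, or both lie in $\{x_3>s-3\sigma\}$. In each case $x=\bar x$. Hence $\tilde y\in\A_1$.

Suppose now that $\A=\A_0$. A nonconstant $W^{1,3}$ map with distortion $|\nabla y|^3/\det\nabla y$ in $L^q$, $q>2$, is open \cite{VM}. By \eqref{H4} this applies to $y$. Near any point of $y(\Pi(Z))$, the degree of $y$ on $\Omega(s-2,s+1)$ is one. Since $p>3$ and $\det\nabla y>0$ a.e., the degree equals the number of preimages almost everywhere \cite[Chapter 5]{FG}. Two distinct preimages of one such point would, by openness, give an open set covered twice. So $y$ is injective on $\Pi(Z)$. Lemma \ref{plane} applies with the constant sequence $y'_j=y'$, and gives $\tilde y\in\A_0$ as above.
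\end{proof}

\section{Decay rate of the stored energy}\label{sec5}

The classes $\A$, the energies $E_y(t)$ and property \eqref{min} are invariant under composition of $y$ with a rigid motion. We first show that the energy of a minimizer becomes small, and then compare its decay with that of linear solutions.

\subsection{Energy estimate for large loads}
Let $y$ be a minimizer, $E=E_y$, and $0\le t\le L-3$. By \eqref{fjm} we may assume that
\[
J(y,\Omega(t,t+3))\le C\big(E(t)-E(t+3)\big).
\]
There is $\epsilon_2>0$ such that, if $E(t)-E(t+3)\le\epsilon_2$, Lemma \ref{cutoff} applies with $s=t+2$ and $\tau=\frac12$. Using $\tilde y$ in \eqref{min} then gives
\[
E(t+3)\le E(t+\tfrac32)\le C_0\big(E(t)-E(t+3)\big).
\]
In every case, therefore,
\begin{equation}\label{drop}
E(t)-E(t+3)\ge\min\Big\{\epsilon_2,\frac{E(t)}{1+C_0}\Big\}.
\end{equation}
This already implies exponential decay at some positive rate.

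\subsection{Linearization}
We need two standard facts. First, let $w\in\mathcal H$ and $T>0$. By Korn's inequality on $\Omega(T,T+1)$ and a linear cut-off, there is $w_T\in\mathcal H$ with
\begin{equation}\label{korn}
w_T=w\ \text{ for }x_3<T,\quad w_T=Ax+b\ \text{ for }x_3>T+1,\quad\E_{w-w_T}(0)\le C\E_w(T),
\end{equation}
where $A$ is skew-symmetric.

Second, suppose that $\epsilon_n\to0$ and that $v_n=(y_n-\id)/\epsilon_n$ converges to $v$ weakly in $H^1$ of every bounded slab of $\Omega(0,\infty)$. Then
\begin{equation}\label{lsc}
\E_v(s)\le\liminf_{n\to\infty}\epsilon_n^{-2}E_{y_n}(s)\quad\text{for all }s\ge0 .
\end{equation}
Indeed, as in \cite{FJM,DNP}, the restriction of $\nabla v_n$ to $\{|\nabla v_n|\le\epsilon_n^{-1/2}\}$, extended by zero, still converges weakly to $\nabla v$. One then uses Taylor's formula on this set, $W\ge0$ elsewhere, and the convexity of $W_0$.

\begin{lemma}\label{step}
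For each $\kappa\in(0,\lambda)$ there are $\ell$, $L_0>\ell$ and $\epsilon_3>0$ such that every minimizer with $E_y(t)\le\epsilon_3$ and $L-t\ge L_0$ satisfies
\[
E_y(t+\ell)\le e^{-2\kappa\ell}E_y(t).
\]
\end{lemma}

\begin{proof}
Take $\kappa'\in(\kappa,\lambda)$, with constant $C'$ in \eqref{lambda}, and fix $\ell>4$ such that
\begin{equation}\label{ell}
C'e^{-2\kappa'(\ell-4)}<e^{-2\kappa\ell}.
\end{equation}
Suppose that no $L_0$ and $\epsilon_3$ work. Translate the coordinate $x_3$ so that $t=0$ in each counterexample. We obtain minimizers $y_n$, on bars whose right ends tend to infinity, with
\begin{equation}\label{contra}
0<\epsilon_n^2:=E_{y_n}(0)\to0,\qquad E_{y_n}(\ell)>e^{-2\kappa\ell}\epsilon_n^2 .
\end{equation}

\emph{Step 1. Compactness.} Normalize $y_n$ by \eqref{fjm} on $\Omega(0,1)$. The rigid motion given by \eqref{fjm} on $\Omega(0,T)$ is then within $C_T\epsilon_n$ of the identity there. Hence $J(y_n,\Omega(0,T))\le C_T\epsilon_n^2$.

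Along a subsequence, $v_n=(y_n-\id)/\epsilon_n$ converges to some $v$, weakly in $H^1$ and strongly in $L^2$ on bounded slabs. By \eqref{lsc}, $\E_v(0)\le1$. We may also assume that the projections of the measures $\epsilon_n^{-2}V(\nabla y_n)\,dx$ to the $x_3$-axis converge weakly to a Radon measure $\mu$ on $(0,\infty)$. Call $s>2$ regular if $\mu(\{s\})=0$.

\emph{Step 2. The upper bound.} We claim that if $s$ is regular and $w\in\mathcal H$ equals $v$ on $\Omega(0,s')$ for some $s'>s$, then
\begin{equation}\label{upper}
\limsup_{n\to\infty}\epsilon_n^{-2}E_{y_n}(s)\le\E_w(s).
\end{equation}
By \eqref{korn}, it suffices to treat $w$ equal to $Ax+b$ for large $x_3$. Replace $y_n$ by $e^{-\epsilon_nA}(y_n-\epsilon_nb)$, and subtract $Ax+b$ from $v$ and $w$. The energies do not change. The new $V(\nabla y_n)$ is at most twice the old one plus $C_A\epsilon_n^2$, so $s$ remains regular, after passing to a further subsequence realizing the upper limit. We may thus assume that $w=0$ for large $x_3$.

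Let $\tau<\min\{\frac12,s'-s\}$, and choose $\phi\in C_c^\infty(\R^3;\R^3)$ with $\|\phi-w\|_{H^1(\Omega(0,\infty))}\le\tau^2$. For large $n$, the map $z_n=\id+\epsilon_n\phi$ is a diffeomorphism of $\R^3$. Put $y_n'=z_n^{-1}\circ y_n$. By \eqref{conj} with $P=I$,
\[
V(\nabla y_n')\le C\big(V(\nabla y_n)+\epsilon_n^2|\nabla\phi(y_n')|^2\big),\qquad y_n'-\id=\epsilon_n\big(v_n-\phi(y_n')\big).
\]
By \eqref{morrey}, $y_n'\to\id$ uniformly on $\Omega(0,s+1)$. For large $n$, Lemma \ref{cutoff} applies to $y_n'$ on the part of the bar with $x_3<s+1$. It gives maps $\tilde y_n$ with
\[
\limsup_{n\to\infty}\epsilon_n^{-2}\int_{\Omega(s-\tau,s)}V(\nabla\tilde y_n)\,dx\le C\Delta(\tau),
\]
where
\[
\Delta(\tau)=\mu([s-\tau,s+\tau])+\int_{\Omega(s-\tau,s+\tau)}\big(|\nabla\phi|^2+\tau^{-2}|w-\phi|^2\big)dx .
\]
In particular $\tilde y_n\to\id$ uniformly on $\Omega(s-\tau,s)$.

The map $z_n\circ\tilde y_n$ belongs to $\A$. It equals $y_n$ for $x_3\le s-\tau$ and $z_n$ for $x_3\ge s$. By minimality, \eqref{conj} and Taylor's formula,
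\[
\limsup_{n\to\infty}\epsilon_n^{-2}E_{y_n}(s-\tau)\le C\Delta(\tau)+\E_\phi(s).
\]
Here $C$ does not depend on $\tau$ or $\phi$. As $\tau\to0$, one has $\Delta(\tau)\to0$ and $\E_\phi(s)\to\E_w(s)$. This proves \eqref{upper}.

\emph{Step 3. The contradiction.} Choose regular points $s\in(2,3)$ and $s_1\in(\ell-1,\ell)$. By \eqref{lsc} and \eqref{upper}, $v(x',x_3+s)$ is a linear solution. Using \eqref{contra}, and \eqref{upper} at $s_1$ with $w=v$, we get
\[
e^{-2\kappa\ell}\le\limsup_{n\to\infty}\epsilon_n^{-2}E_{y_n}(s_1)\le\E_v(s_1)\le C'e^{-2\kappa'(\ell-4)}.
\]
This contradicts \eqref{ell}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Constants may now depend on $\kappa$. By \eqref{drop}, as long as $E=E_y$ exceeds $\epsilon_3$, it decreases by a fixed amount over each interval of length $3$. Hence there is $t_0\le C(1+E(0))$ such that either $L\le t_0$ or $E(t_0)\le\epsilon_3$. In the first case \eqref{decay} is trivial. In the second, iteration of Lemma \ref{step} and the monotonicity of $E$ give
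\[
E(t)\le e^{-2\kappa(t-t_0-L_0-\ell)}E(0)\quad\text{for }0\le t<L,
\]
which is \eqref{decay}.

Put $D=e^{CE(0)}E(0)$. Cover $\Omega$ by the slabs $U_n=\Omega(n,n+2)$, $n\ge0$, with the last one shifted to end at $L$ if $L<\infty$. By \eqref{fjm} and \eqref{decay}, there are rigid motions $r_n$ with $\|y-r_n\|_{H^1(U_n)}^2\le CDe^{-2\kappa n}$. Comparing them on the overlaps gives
\[
|\nabla r_{n+1}-\nabla r_n|+\frac{|r_{n+1}(x)-r_n(x)|}{1+|x_3-n|}\le CD^{1/2}e^{-\kappa n}\quad\text{for }x\in\Omega .
\]
Let $r$ be the limit of the $r_n$, or the last of them. Then $\|y-r\|_{H^1(U_n)}^2\le CDe^{-2\kappa n}$. Summing over the slabs which meet $\Omega(t,L)$, and applying \eqref{coercive} to $R^{-1}\nabla y$, proves \eqref{rigid}.\qed

\subsection{Proof of Theorem \ref{loads}}
For polyconvex $W$ and $p>3$, the energy on a bounded slab is weakly lower semicontinuous in $W^{1,p}$ \cite{Ball77}. Weak convergence there implies uniform convergence, and this preserves the approximation property defining $\A_1$. Hence the direct method applies in $\A$, also for $L=\infty$.

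(i) By \eqref{fjm}, \eqref{coercive} and Morrey's inequality, for each $y\in\A$ there is a rigid motion $r$ with $|y-r|\le CE_y(0)^{1/p}$ on $\Omega(0,1)$. Since $\nu$ has zero resultant, the total energy is invariant under translations and is at least $E_y(0)-C\|\nu\|(1+E_y(0)^{1/p})$. So it attains its minimum. Any $y$ attaining it satisfies \eqref{min}. Comparison with $r$ gives
\[
E_y(0)\le\int(y-r)\cdot d\nu\le C\|\nu\|E_y(0)^{1/p},
\]
which is the stated bound.

(ii) Suppose that \eqref{decay} holds, with some $\kappa$ and $C$, for all minimizers on $\Omega(0,\infty)$ of sufficiently small energy. Let $v$ be a linear solution. Write $\|w\|^2=\E_w(0)$, and let $\langle\cdot,\cdot\rangle$ be the associated bilinear form. By \eqref{korn}, and since infinitesimal rigid displacements have zero energy, there are $\phi_k\in C_c^\infty(\R^3;\R^3)$ with $\|\phi_k-v\|\to0$.

For fixed $k$ and small $\epsilon$, let $y_\epsilon$ minimize the energy among the maps in $\A$ equal to $\id+\epsilon\phi_k$ on $\Omega(0,1)$. Comparison with $\id+\epsilon\phi_k$ gives $\limsup_{\epsilon\to0}\epsilon^{-2}E_{y_\epsilon}(0)\le\|\phi_k\|^2$. By \eqref{fjm}, a subsequence of $(y_\epsilon-\id)/\epsilon$ converges weakly on bounded slabs to some $v_k$, which equals $\phi_k$ on $\Omega(0,1)$. By \eqref{lsc} and the assumed estimate,
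\[
\|v_k\|\le\|\phi_k\|,\qquad\E_{v_k}(t)\le Ce^{-2\kappa t}\|\phi_k\|^2 .
\]
The difference $w_k=v_k-\phi_k$ vanishes on $\Omega(0,1)$, so $\langle v,w_k\rangle=0$. The first inequality therefore gives
\[
\|w_k\|^2\le-2\langle\phi_k,w_k\rangle=2\langle v-\phi_k,w_k\rangle .
\]
Hence $\|v_k-v\|\le3\|\phi_k-v\|\to0$, and $\E_v(t)\le Ce^{-2\kappa t}\E_v(0)$. As $v$ was arbitrary, $\kappa\le\lambda$.\qed

\end{document}
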